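\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{nada}[prop]{}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
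\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Rea}{Re}

\title{Smooth affine varieties with prescribed cells and weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F35 (primary), 14F42, 32S35, 55P62 (secondary).}
\keywords{weight filtration, homotopy type, affine modification, motivic cell complex, formality}

\begin{document}

\begin{abstract}
We prove that every finite motivic cell complex over $\CC$ whose $p$-cells have weights in $[p,2p)$
has the unstable $\Af^1$-homotopy type of a smooth rational affine variety. The attaching maps are arbitrary.
Cells are attached by affine modifications, using an algebraic homotopy extension property.
We deduce an integral converse to the principle that purity implies formality: a finite $3$-connected complex
with cells only in even dimensions is homotopy equivalent to a smooth variety with pure cohomology
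if and only if it is rationally formal.
\end{abstract}
\maketitle

\section*{Introduction}
On a smooth complex algebraic variety, Deligne's weights \cite{De} in cohomological degree $p$ range from $p$ to $2p$.
Morgan \cite{Mg} showed that they come from a grading of the minimal model, and deduced that some finite simply connected
complexes are not homotopy equivalent to any smooth variety. The best known restriction of this kind is that
purity implies formality: if $H^p$ is pure of weight $p$ for every $p$, then the rational homotopy type is formal
(see \cite{DGMS} for projective manifolds, \cite{Du} for smooth varieties and \cite{CH} in general).

Weights also exist over the integers, by the work of Gillet--Soul\'e \cite{GS}, Guill\'en--Navarro Aznar \cite{GN}
and Cirici--Guill\'en \cite{CG}. This raises the converse problem. If a finite complex carries weights in the allowed range,
is it the homotopy type of a smooth variety, or are there further restrictions, for instance on torsion?
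The difficulty is that the evident way of attaching a cell to a variety creates singularities.
For a single cell, Asok, Doran and Fasel \cite{ADF} showed that the motivic spheres $S^{2q-1,q}$ and $S^{2q,q}$ are
modelled by affine quadrics, and that $S^{p,q}$ has no smooth model if $p>2q$.
In the context of Oka theory, Guo, Kusakabe and Wang ask which finite complexes with finite fundamental group
are homotopy equivalent to algebraically elliptic manifolds (Problem 5.13 of \cite{GKW}).

A motivic cell of type $(p,q)$ is a cone attached along $S^{p-1,q}$. On complex points it is a $p$-cell, and its weight is $2q$.
We prove that \emph{every finite complex whose cells satisfy $q<p\leq 2q$ is $\Af^1$-equivalent to a smooth affine variety},
which can be taken rational and algebraically elliptic (Theorem \ref{main}).
Thus, apart from the top weight, Deligne's bounds are the only condition.
The equivalence is unstable and integral, and the attaching maps are arbitrary.
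We then turn to ordinary complexes, and prove that \emph{a finite $3$-connected complex with cells only in even dimensions
is homotopy equivalent to a smooth variety with pure cohomology if and only if it is rationally formal} (Theorem \ref{formal}).
For these complexes there is no torsion obstruction at all.

The construction is the following. Given smooth affine varieties $U$ and $V$ and a family of loops $V\times\Gm\to U$,
an affine modification (see \cite{KZ}) fills these loops with discs, by adding to $U\times\Af^N\times\Gm$ a divisor
of the homotopy type of $V$. If $V$ is a model of the wedge $U\vee S^{p-2,q-1}$, the net effect on $U$ is to attach exactly one cell
of type $(p,q)$. The sphere is smaller than the cell, and this allows an induction.
To carry it out, every motivic homotopy class of maps into $U$ must be represented by a morphism.
This was proved for a large class of homogeneous spaces by Asok, Hoyois and Wendt \cite{AHW2}.
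We prove it for a class of varieties which is stable under our modifications (Theorem \ref{naive}).

Theorem \ref{main} uses only the foundations of motivic homotopy theory. Theorem \ref{formal} uses in addition two recent results,
which we take as black boxes (Theorem \ref{boxes}). The way we apply them is due to Asok, Bachmann and Hopkins \cite{ABH}.
\medskip

Section \ref{prelims} fixes notation and recalls the facts that we need.
In Section \ref{sec_hep} we prove the homotopy extension property and represent homotopy classes by morphisms.
In Section \ref{sec_models} we construct the smooth models.
Section \ref{sec_lift} compares motivic and topological attaching maps, and Section \ref{sec_formal} treats formal complexes.

\section{Preliminaries}\label{prelims}
All varieties are defined over $\CC$, and are not assumed to be connected.

\begin{nada}[Motivic spaces]\label{morel}
We work in the $\infty$-category of motivic spaces of \cite{MV}. Pushouts, cofibres and fibres are homotopical, and
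$\simeq$ denotes $\Af^1$-equivalence. Put $S^{p,q}=S^{p-q}\wedge\Gm^{\wedge q}$, and let $\pi_{p,q}(\Xx)$ be the set of pointed
homotopy classes $S^{p,q}\to\Xx$. Complex realization $\Rea$ sends a smooth variety to its complex points, and preserves colimits
and finite products.

We use the following results of Morel (Chapter 6 of \cite{Mo}).
The $\Af^1$-localization preserves the connectivity of Nisnevich sheaves of spaces and of complexes of sheaves.
A simply connected sheaf of spaces, or a complex, is $\Af^1$-local if and only if its homotopy, or homology, sheaves are
strictly $\Af^1$-invariant. If $\Xx$ is connected, then $\pi_{p,q}(\Xx)$ is the value on $\Spec\CC$ of the $q$-fold contraction of the
sheaf $\pi_{p-q}(\Xx)$. In particular $\pi_{q,q}(\Xx)$ is trivial.
\end{nada}

\begin{lem}\label{gluing}
Let $X\to\Af^1$ be a smooth morphism with fibre $X_0$ over $0$. Let $V$ be smooth, and let $V\times\Af^1\to X$ be a morphism over $\Af^1$
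such that $V\to X_0$ is an equivalence. Then $X$ is equivalent to the pushout of $V\leftarrow V\times\Gm\to X-X_0$.
\end{lem}
\begin{proof}
Form the pushout of $V\times\Af^1\leftarrow V\times\Gm\to X-X_0$ in motivic spaces over $\Af^1$. Its map to $X$ is an equivalence
over $\Gm$ and over $0$. By the gluing theorem (\cite{MV}, \S3, Theorem 2.21) it is an equivalence.
Forgetting the base preserves colimits.
\end{proof}

\begin{teo}[\cite{AHW1}, Theorem 5.1.3]\label{ahw}
Let $F$ be a presheaf of spaces on smooth varieties, with $F(\emptyset)$ contractible and $\pi_0F$ $\Af^1$-invariant on affine varieties.
Assume that $F(A)$ is the homotopy pullback of $F(B)\to F(B_a)\leftarrow F(A_a)$ whenever $A\to B$ is an \'etale map of smooth algebras
and $A/a\cong B/a$. Then $\pi_0F(V)\to[V,F]_{\Af^1}$ is bijective for every smooth affine $V$.
\end{teo}

\begin{defi}
A pointed motivic space is an \textit{admissible complex} if it is obtained from a point by finitely many cofibre sequences
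$$S^{p-1,q}\lra\Kk\lra\Kk',\qquad q<p\leq 2q.$$
We say that $\Kk'$ is obtained from $\Kk$ by attaching a \textit{cell of type $(p,q)$}.
\end{defi}

Admissible complexes are connected. By \ref{morel}, the cells with $p=q+1$ are attached trivially, so we may always attach them first.

The next notion is a polynomial version of uniform retract rationality (see \cite{Ba}).

\begin{defi}
A smooth affine variety $U$ is \textit{parametrizable} if every point has a Zariski neighbourhood over which
some morphism $\varphi:\Af^m\to U$ has a section.
\end{defi}

The following observation underlies Gromov's extension of sprays \cite{Gr} and Quillen's patching \cite{Q2}.

\begin{lem}\label{poles}
Let $U$ be affine, $a\in R$ a non-zero-divisor and $z$ a tuple of variables. If $g\in U(R_a[z])$ and $g(0)\in U(R)$,
then $g(a^Nz)\in U(R[z])$ for $N\gg0$.
\end{lem}
\begin{proof}
Embed $U$ in an affine space, and clear the denominators of the terms of positive degree in $z$.
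\end{proof}

\section{Extension of homotopies}\label{sec_hep}
In this section $U$ is a connected parametrizable variety. A \textit{spray} is a morphism $s:U\times\Af^m\to U$ with $s(u,0)=u$.
A \textit{path over $W$} is a morphism $h:W\times\Af^1\to U$, and its \textit{origin} is $h(-,0)$.
We first show how to move one path along another. We then extend paths from smooth subvarieties, and verify the hypotheses of Theorem \ref{ahw}.

\begin{lem}\label{spray}
There exist a spray $s$, a function $\beta\in\Oo(U\times U)$ equal to $1$ on the diagonal, and a morphism $\sigma:\{\beta\neq0\}\to\Af^m$
vanishing on the diagonal, such that $s(u,\sigma(u,u'))=u'$. In particular $s$ is dominating, and $U$ is algebraically elliptic.
\end{lem}
\begin{proof}
Call $a\in\Oo(U)$ \textit{good} if there are a spray $s$ and a rational map $\sigma$ with $s(u,\sigma(u,u'))=u'$, such that $\sigma$ is regular and zero
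at $(u,u)$ whenever $a(u)\neq0$. In this case, by the Nullstellensatz, there is a function $\beta$ such that $\beta\sigma$ is regular and
$\beta(u,u)$ is a power of $a(u)$. We must show that $1$ is good.

If $\varphi:\Af^m\to U$ has a section $\rho$ over $\{a\neq0\}\neq\emptyset$, then $s(u,z)=\varphi(\rho(u)+a(u)^Nz)$ is a spray for $N\gg0$,
and $\sigma=(\rho(u')-\rho(u))/a(u)^N$ shows that $a$ is good. Such elements generate the unit ideal, and multiples of good elements are good.
So it suffices to show that if $a$ and $b$ are good, then so is $c=a+b$. We may assume that $a,b,c\neq0$.

Let $(s_1,\sigma_1,\beta_1)$ and $(s_2,\sigma_2,\beta_2)$ be data for $a$ and $b$, with $\beta_1=a^k$ and $\beta_2=b^k$ on the diagonal.
Write $c^{2k}=a^ka'+b^kb'$, and view $a'$, $b$, $b'$ as functions of the second variable $u'$. Put
$$\chi=\frac{\beta_1a'}{\beta_1a'+b^kb'},\qquad u_1=s_1(u,\chi\sigma_1),\qquad \sigma=(\chi\sigma_1,\ \sigma_2(u_1,u')).$$
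The spray $s(u,z,z')=s_2(s_1(u,z),z')$ satisfies $s(u,\sigma)=u'$.
Consider a point of the diagonal at which $c\neq0$, and let $I$ be the ideal of the diagonal in its local ring.
The components of $\chi\sigma_1$ lie in $I$. If $b\neq0$ at this point, so do those of $\sigma_2(u_1,u')$.
Otherwise $a\neq0$, so the components of $\sigma_1$ lie in $I$. Since $b^k$ divides $1-\chi$, we get $u_1\equiv u'$ modulo $b^kI$.
Hence $\beta_2(u_1,u')$ is $b^k$ times a unit, while $(\beta_2\sigma_2)(u_1,u')\equiv0$ modulo $b^kI$.
Again the components of $\sigma_2(u_1,u')$ lie in $I$.
\end{proof}

\begin{lem}\label{transport}
Let $h$ be a path over a smooth affine variety $W$. There is a morphism $\Phi:W\times\Af^1\times U\to U$ such that
$\Phi(w,t,h(w,0))=h(w,t)$, and such that $\Phi(w,t,u)=u$ whenever $t=0$ or $h(w,-)$ is constant.
\end{lem}
\begin{proof}
Let $f$ be the origin of $h$. Put $b(w,t)=\beta(f(w),h(w,t))$ and $c(w,u)=\beta(f(w),u)$.
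The map $s(s(f,z),\sigma(f,h))$ is regular where $b\neq0$, and equals $h$ for $z=0$. By Lemma \ref{poles},
$$G(w,t,z)=s\big(s(f,b^Nz),\sigma(f,h)\big)$$
is regular everywhere for $N\gg0$. The map $\Psi(w,t,u)=G(w,t,\sigma(f(w),u))$ is regular where $c\neq0$.
It equals $h(w,t)$ if $u=f(w)$. If $t=0$ or $h(w,-)$ is constant, then $b=1$ and $\sigma(f,h)=0$, so that $\Psi=u$.
By Lemma \ref{poles} again, $\Phi=\Psi(w,c^{N'}t,u)$ is regular for $N'\gg0$. It has the required properties,
since $c(w,f(w))=1$ and $U$ is irreducible.
\end{proof}

The \textit{faces} of $\Af^n$ are the hyperplanes $x_i=0$ and $x_i=1$.

\begin{lem}\label{faces}
Let $Y$ be smooth and affine, $Z\subset Y$ a closed subset, and $H$ a path over $Y\times\Af^n$.
For each face $F$ let $h_F$ be a path over $Y\times F$. Assume that the $h_F$ agree on intersections, and agree with $H$ over $Z$ and for $t=0$.
Then there is a path over $Y\times\Af^n$ which restricts to every $h_F$, and agrees with $H$ over $Z$ and for $t=0$.
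\end{lem}
\begin{proof}
We correct $H$ on one face $F=\{x_i=\epsilon\}$ at a time. Let $g$ be the restriction of $H$ to $W=Y\times F$, and let $h=h_F$.
Lemma \ref{transport}, applied over $W\times\Af^1$ to the path $\tau\mapsto h(w,x+\tau)$, gives a morphism $\Theta(w,x,\tau,u)$. Put
$$e(w,t,r)=\Theta\big(w,\,(1-r)t,\,rt,\,g(w,(1-r)t)\big).$$
As a function of $r$, this is a path from $g(w,t)$ to $h(w,t)$. It is constant if $t=0$ or if $g(w,-)=h(w,-)$.
Let $\Phi(w,t,r,u)$ be given by Lemma \ref{transport} for this path.
Let $\pi:Y\times\Af^n\to W$ be the projection, and let $\ell$ be the affine function of $x_i$ equal to $1$ on $F$ and to $0$ on the opposite face.
Replace $H(y,t)$ by $\Phi(\pi(y),t,\ell(y),H(y,t))$.
The new path restricts to $h_F$. It is unchanged for $t=0$, over $Z$ and on the opposite face.
It is also unchanged on any other face $F'$ already treated, because $\pi$ maps $F'$ to $F\cap F'$, where $g=h$.
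\end{proof}

We say that a path over $W$ is \textit{rationally induced} if it is the pullback, along a morphism $W\to O$, of a path over
an affine open subset $O$ of an affine space.

\begin{lem}\label{generic}
Every path $h$ over a smooth affine variety $W$ is rationally induced on a dense open subset.
\end{lem}
\begin{proof}
Assume that $W$ is connected, with function field $K$. Write $K=K_0[x]/(\varpi)$ with $K_0$ purely transcendental over $\CC$,
and let $R=K_0[x]_{(\varpi)}$. This is a discrete valuation ring with residue field $K$, and it is a localization of a polynomial ring over $\CC$.
So it suffices to lift $h\in U(K[t])$ to $U(R[t])$.

Since $U$ is parametrizable, $h=\varphi(\xi)$ for some $\varphi:\Af^m\to U$ and $\xi\in K(t)^m$.
Let $Z=\Spec L\subset\Af^1_K$ be the reduced set of poles of $\xi$, and $z\in L$ the class of $t$.
We first extend $Z$ to a divisor in $\Af^1_R$ which retracts onto $Z$.

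The finite \'etale $R$-algebra $B=L\otimes_{K_0}R$ is a product of semilocal Dedekind domains, and multiplication identifies $L$ with a factor of
$B/\varpi=L\otimes_{K_0}K$. Let $\Spec B'$ be obtained from $\Spec B$ by removing the closed points outside this factor.
Then $B'$ is an $L$-algebra, it is \'etale over $R$, and $B'/\varpi=L$.
By weak approximation there is an element $\tau\in B'$ which reduces to $z$ and has a pole at each removed point.
These conditions are preserved by adding elements of $\varpi B$, so we may also assume that $\tau$ generates
the \'etale algebra $B[1/\varpi]$ over $R[1/\varpi]$.
By the choice of the poles, $B'$ is integral, hence finite, over $R[\tau]$.
The module $Q=B'/R[\tau]$ is therefore killed by a power of $\varpi$. We also have $Q=\varpi Q$, because $L=K[z]$. So $B'=R[\tau]$.

Thus $B'=R[t]/(b)$ for a polynomial $b$ whose reduction defines $Z$. Since $B'$ is \'etale over $R$, the $b$-adic completion of $R[t]$
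is $B'[[\theta]]$ with $\theta=t-\tau$. Its reduction is the completion $L[[\theta]]$ of $K[t]$ along $Z$.
Expand $\xi=\sum_{k\geq-d}c_k\theta^k$ with $c_k\in L^m$, and view this as a series over $B'$ through $L\to B'$.
Its image under $\varphi$ has no pole. Since $\varphi$ is polynomial, the same holds for any series congruent to it modulo $\theta^N$, if $N\gg0$.
Choose $\xi^+\in b^{-d}R[t]^m$ with such an expansion. After adding a multiple of $b^N$, we may assume that $\xi^+$ reduces to $\xi$.
Then $\varphi(\xi^+)$ has no pole along $b=0$. It lies in $U(R[t])$ and lifts $h$.
\end{proof}

The passage from the generic point to all points follows the method of Lindel \cite{Li}. Compare \cite{Ba}.

\begin{lem}\label{local}
Every path $h$ over a smooth affine variety $W$ is rationally induced near each point $w$.
\end{lem}
\begin{proof}
Assume that $W$ is connected of dimension $d$. By Lemma \ref{generic} we have $h=H(y)$ on some non-empty set $\{a\neq0\}$,
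where $H$ is a path over $\{D\neq0\}\subset\Af^k$. We may assume that $a(w)=0$.
A general linear projection $W\to\Af^d$ is finite, is \'etale at $w$, and has $w$ as the only zero of $a$ in the fibre through $w$.
Let $R_0\subset R$ be the local rings of $\Af^d$ and $W$ at these points.
Then $R/a^N$ is finite and unramified over $R_0$, with the same residue field, so that $R=R_0+a^NR$ for all $N$.
Since $R_0$ and $R$ have the same completion, the kernel of $R_0\to R/a$ is principal and generates $aR$.
After multiplying $a$ by a unit of $R$, we may assume that $a\in R_0$.

Let $z=(z_1,\dots,z_k)$, and let $B_0\subset B$ be the localizations of $R_0[z]\subset R[z]$ at the closed point $(w,0)$.
We have $y\in R_a^k$, the element $D(y)$ is a unit of $R_a$, and $H(y)\in U(R[t])$.
Hence for $N\gg0$ we have $D(y+a^Nz)\in D(y)(1+aR[z])$ and $H(y+a^Nz)\in U(B[t])$.
Write $y=y_0+a^N\zeta$, with $y_0\in(R_0)_a^k$ and with $\zeta\in R^k$ vanishing at $w$. The coefficients of
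$$H(y_0+a^Nz)=H(y+a^N(z-\zeta))$$
lie in $B$ and in the fraction field of $B_0$. By faithful flatness they lie in $B_0$, which is a local ring of $\Af^{d+k}$.
The substitution $z=\zeta$ defines a homomorphism $B_0\to R$ which carries this path to $h$.
\end{proof}

\begin{prop}\label{hep}
Let $W\subset Y$ be a closed immersion of smooth affine varieties and $f:Y\to U$ a morphism.
Every path $h$ over $W$ with origin $f|_W$ extends to a path over $Y$ with origin $f$.
\end{prop}
\begin{proof}
We may assume that $Y$ is connected. As in \cite{Q2}, let $J$ be the set of those $c\in\Oo(Y)$ for which there is a morphism
$\Phi_c:Y\times\Af^2\times U\to U$ with
$$\Phi_c(y,x,0,u)=u,\qquad \Phi_c(w,x,t,h(w,x))=h(w,x+c(w)t)\quad\text{for }w\in W.$$
Rescaling $t$ shows that $J$ is stable under multiplication by $\Oo(Y)$. The formula
$$\Phi_{c+c'}(y,x,t,u)=\Phi_{c'}\big(y,\,x+c(y)t,\,t,\,\Phi_c(y,x,t,u)\big)$$
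shows that it is an ideal. It contains the ideal of $W$.

Let $w\in W$. By Lemma \ref{local}, near $w$ the path $h$ is pulled back from a path $H$ over an affine open subset $O$ of an affine space.
The morphism to $O$ extends to a neighbourhood $\{c\neq0\}$ of $w$ in $Y$.
Apply Lemma \ref{transport} over $O\times\Af^1$ to $t\mapsto H(-,x+t)$, pull back to $\{c\neq0\}$, and replace $t$ by $c^Nt$.
By Lemma \ref{poles} this shows that $c^N\in J$. Hence $1\in J$, and $\Phi_1(y,0,t,f(y))$ is the required extension.
\end{proof}

\begin{teo}\label{naive}
Let $U$ be connected and parametrizable, and let $V$ be smooth and affine. Every element of $[V,U]_{\Af^1}$ is represented by a morphism.
\end{teo}
\begin{proof}
Let $F(V)$ be the cubical set whose $n$-cubes are the morphisms $V\times\Af^n\to U$. We use the homotopy theory of cubical sets of \cite{Ja}.
As a presheaf of spaces, $F$ is the homotopy colimit of the presheaves $\Hom(-\times\Af^n,U)$ over the opposite of the cube category,
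which is weakly contractible. The inclusion of $U$ in each of these is an $\Af^1$-homotopy equivalence. So $U\simeq F$, and
it suffices to check the hypotheses of Theorem \ref{ahw}. Only the last one is not immediate.

By Lemma \ref{faces} with $Z=\emptyset$ and $H$ constant in $t$, every $F(V)$ is a Kan complex.
Let $A\to B$ and $a$ be as in Theorem \ref{ahw}. We may assume that $A$ is a domain and $a\neq0$.
The $n$-cubes of the homotopy pullback are the triples $(f',f,h)$, where $f'\in F(B)_n$, $f\in F(A_a)_n$, and $h$ is a path from $f$ to $f'$
over $\Spec B_a\times\Af^n$. Since $U$ is a Nisnevich sheaf, $F(A)$ is the subcomplex on which $h$ is constant.
We must deform any triple with $h$ constant on the faces into this subcomplex, relative to the faces.

Choose generators $\bar y=(\bar y_1,\dots,\bar y_k)$ of $B$ over $A$. They embed $\Spec B_a$ in $\Spec A_a[y]$.
By Proposition \ref{hep} and Lemma \ref{faces}, $h$ extends to a path $H(y,t)$ over $\Spec A_a[y]\times\Af^n$ which has origin $f$
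and is constant on the faces. We omit the coordinates of $\Af^n$ from the notation.
Since $H(\bar y,1)=f'$, Lemma \ref{poles} shows that $H(\bar y+a^Nz,1)$ is defined over $B[z]$ for $N\gg0$.
Since $A/a^N\cong B/a^N$, there is $y'\in A^k$ congruent to $\bar y$ modulo $a^N$. Put $y(r)=\bar y+r(y'-\bar y)$. Then
$$r\mapsto\big(H(y(r),1),\ f,\ H(y(r),t)\big)\quad\text{and}\quad r\mapsto\big(H(y',1),\ H(y',r),\ H(y',r+(1-r)t)\big)$$
are two successive homotopies relative to the faces. They lead from $(f',f,h)$ to a triple whose path is constant.
\end{proof}

\section{Smooth models of cell complexes}\label{sec_models}
A \textit{model} of a motivic space is a parametrizable variety with rational connected components which is equivalent to it.
In this section we show that every admissible complex has a model. The basic construction is a dilatation along the graph of a family of loops.

\begin{prop}\label{modif}
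Let $U$ and $V$ be non-empty parametrizable varieties, with $U$ connected, and let $\lambda:V\times\Gm\to U$ be a morphism.
There is a connected parametrizable variety $X$, birational to the product of $U$ with an affine space, which is equivalent to the pushout of
$$V\longleftarrow V\times\Gm\stackrel{\gamma}{\lra}U\times\Gm,\qquad\gamma(v,t)=(\lambda(v,t),t).$$
\end{prop}
\begin{proof}
Let $A=\Oo(V)$. Embed $V$ in some $\Af^N$ and replace $U$ by $U\times\Af^N$, so that $\gamma$ becomes a closed immersion.
Let $I\subset R=\Oo(U)[t^{\pm1}]$ be its ideal. Increasing $N$ adds free summands to $I/I^2$, and $K_0(A[t^{\pm1}])=K_0(A)$.
So we may assume that $I/I^2=P[t^{\pm1}]$ for a projective $A$-module $P$. Let $E=\Spec\Sym_AP$.

Take $s$, $\beta$, $\sigma$ as in Lemma \ref{spray}. The differential of $s$ maps the trivial bundle of rank $m$ onto the normal bundle
$E\times\Gm$ of $\gamma$. Composing a linear splitting with $s$, we obtain a morphism $\psi:E\times\Gm\to U\times\Gm$ over $\Gm$
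which extends $\gamma$ and induces the identity on normal bundles.

Let us construct $X$. Choose a finitely generated $\CC[t]$-algebra $B_0\subset R$ with $B_0[1/t]=R$, whose image in $R/I$ is $A[t]$.
It can be generated by lifts of generators of $A$ and by elements of $I$.
Choose a finitely generated $B_0$-module $Q\subset I$ with $Q[1/t]=I$, whose image in $I/I^2$ is $P[t]$. Put
$$B=B_0[t^{-e}Q],\qquad X=\Spec B.$$
By finite generation, for $e\gg0$ we have $I\cap B_0\subset t^{1-e}Q$ and $I^2\cap Q\subset t^{1-e}Q\cdot Q$.
Hence $I\cap B_0$ and $t^{-e}(I^2\cap Q)$ lie in $tB$. It follows that the inclusion of $B_0$ and the map $t^{-e}:Q\to B$ induce a surjection
$\Sym_AP\to B/tB$.

Let $\psi_e(x,t)=\psi(t^ex,t)$, where $t^e$ acts on the fibres of $E$. For $e\gg0$, the pullback by $\psi_e$ of a generator $f$ of $B_0$ is
its class in $A[t]$ plus a multiple of $t$. For a generator $f$ of $Q$, the pullback of $t^{-e}f$ is its class in $P[t]$ plus a multiple of $t$.
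So $\psi_e$ extends to a morphism $E\times\Af^1\to X$, which gives a left inverse to the above surjection.
Thus $X_0=E$ and $X-X_0=U\times\Gm$. The morphism $X\to\Af^1$ is flat with smooth fibres, hence smooth.
Lemma \ref{gluing}, applied to the restriction of $\psi_e$ to $V\times\Af^1$, identifies the homotopy type of $X$.

Let us prove that $X$ is parametrizable. The variety $E$ is parametrizable, being a direct summand of a trivial bundle over $V$.
Given $\varphi:\Af^k\to E$, put $\theta_0=\psi_e\circ(\varphi\times1):\Af^k\times\Af^1\to X$.
Let $u:X-X_0\to U$ be the projection. By Lemma \ref{poles}, for $l\gg0$ the formula
$$\theta(\zeta,t,z,z')=\Big(s\big(s(u\theta_0(\zeta,t),t^lz),t^lz'\big),\ t\Big)$$
extends to a morphism from an affine space to $X$.

Consider first a point $x$ with $t(x)\neq0$. Fix $\zeta$ and put $u_0(t)=u\theta_0(\zeta,t)$. Since $U$ is irreducible, there is $u_1\in U$
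such that $\beta(u_0(t),u_1)$ and $\beta(u_1,u)$ do not vanish at $x$.
Then $z=t^{-l}\sigma(u_0(t),u_1)$ and $z'=t^{-l}\sigma(u_1,u)$ define a section of $\theta$ near $x$.

Now let $x\in X_0$, and choose $\varphi$ with a section near $x$. The morphism $\theta_0$ is smooth along this section,
so the section lifts modulo $t^n$ for any $n$. Hence there is a morphism $\zeta$ from a neighbourhood of $x$ in $X$ to $\Af^k$ such that
$g=\theta_0(\zeta,t)$ is the identity modulo $t^n$. The coordinates of $u$ have poles of bounded order along $X_0$. So for $n\gg0$ we have
$\beta(ug,u)\equiv1$ modulo $t$, and $(\beta\sigma)(ug,u)\equiv0$ modulo $t^l$.
Then $(\zeta,t,t^{-l}\sigma(ug,u),0)$ is regular near $x$, and is a section of $\theta$.
\end{proof}

\begin{cor}\label{operations}
Let $\Kk$ and $S$ be pointed motivic spaces, with $\Kk$ connected. Assume that $\Kk$ and $\Kk\vee S$ have models.
\begin{enumerate}[(1)]
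\item The cofibre of any pointed map $\alpha:S\wedge\Gm\to\Kk$ has a model.
\item If $S$ is a simplicial suspension, then $\Kk\vee S\vee(S\wedge\Gm)$ has a model.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{naive}, we may apply Proposition \ref{modif} to any homotopy class $\lambda$.

For (1), take $U\simeq\Kk$ and $V\simeq\Kk\vee S$. Let $\lambda$ be the projection on $\Kk\times\Gm$, and the map induced by $\alpha$ on $S\times\Gm$.
Factor the projection $V\times\Gm\to V$ as
$$(\Kk\vee S)\times\Gm\lra\Kk\vee(S\wedge(\Gm)_+)\lra\Kk\vee S.$$
The first map is a cobase change of $\Kk\times\Gm\to\Kk$, and $\gamma$ is the identity on $\Kk\times\Gm$.
So pushing out along it turns $U\times\Gm$ into $\Kk$. Hence $X$ is the pushout of
$$S\longleftarrow S\wedge(\Gm)_+\lra S\wedge\Gm\stackrel{\alpha}{\lra}\Kk.$$
The pushout of $S^0\leftarrow(\Gm)_+\to\Gm$ is contractible, so $X$ is the cofibre of $\alpha$.

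For (2), take $U\simeq\Kk\vee S$ and $V\simeq\Kk$, and let $\lambda$ be the projection followed by the inclusion.
Then $X\simeq\Kk\vee(S\wedge(\Gm)_+)$. Since $S$ is a suspension, $S\wedge(\Gm)_+\simeq S\vee(S\wedge\Gm)$.
\end{proof}

\begin{example}\label{base}
Let $f(x)$ be a polynomial of degree $r\geq0$ with simple roots. The rational threefold
$$U_r=\{tv+f(x)w=1\}\subset\Af^4$$
is a model of the wedge of $r$ copies of $S^{3,2}$. Indeed, let $C=\{f(x)w=1\}$, which is the affine line minus $r$ points.
The function $t$ is smooth, its zero fibre is $C\times\Af^1$, and the complement of this fibre is $\Af^2\times\Gm$.
Lemma \ref{gluing}, applied to the subvariety $v=0$, shows that $U_r$ is the join $\Sigma C\wedge\Gm$.
By homotopy purity \cite{MV}, $\Sigma C\simeq\Af^1/C$ is a wedge of $r$ copies of $S^{2,1}$.
The morphism $\Af^3\to U_r$ given by
$$(x,a,b)\mapsto\big(x,\ t=1+af,\ v=1+bf,\ w=-a-b-abf\big)$$
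is an isomorphism over $f\neq0$. Any other point has $t\neq0$, and is moved into this open set by one of the automorphisms
$x\mapsto x+ct$, $v\mapsto v-w(f(x+ct)-f(x))/t$. So $U_r$ is parametrizable.
\end{example}

\begin{teo}\label{main}
Every admissible complex is $\Af^1$-equivalent to a smooth affine variety which is rational and algebraically elliptic.
\end{teo}
\begin{proof}
By Lemma \ref{spray} it suffices to show that every admissible complex $\Kk$ has a model.
Order the types $(p,q)$ lexicographically by $(p-q,q)$. A finite multiset of types decreases when one of its elements is replaced by finitely many
smaller ones, possibly none. This order on multisets is well-founded. We argue by induction on the multiset of types of the cells of $\Kk$.

Assume that some cell has $p-q\geq2$. Since the cells with $p-q=1$ may be attached first, $\Kk$ is the cofibre of a map
$$S^{p-2,q-1}\wedge\Gm=S^{p-1,q}\lra\Kk',$$
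where $p-q\geq2$ and $\Kk'$ has one cell less. The type $(p-2,q-1)$ is admissible and smaller than $(p,q)$.
So $\Kk'$ and $\Kk'\vee S^{p-2,q-1}$ have models, and Corollary \ref{operations}(1) applies.

Otherwise $\Kk$ is a wedge of spheres $S_q=S^{q+1,q}$ with $q\geq1$.
If $\Kk=\Ww\vee S_1$, apply Corollary \ref{operations}(1) to $\Ww$, with $S=S^0$ and $\alpha$ constant.
A model of $\Ww\vee S^0$ is obtained by adding a disjoint point to a model of $\Ww$.
If all the spheres are equal to $S_2$, or if there are none, use Example \ref{base}.

In the remaining case, $\Kk=\Ww\vee S_{q+1}$ with $q\geq2$. By induction the four spaces
$$\Ww,\qquad\Ww\vee S_q,\qquad\Ww\vee S_{q-1},\qquad\Ww\vee S_{q-1}\vee S_q$$
have models. By Corollary \ref{operations}(2), so do $\Kk\vee S_q$ and $\Kk\vee S_q\vee S_{q-1}$.
Now apply Corollary \ref{operations}(1) to the inclusion $S_{q-1}\wedge\Gm=S_q\to\Kk\vee S_q$, whose cofibre is $\Kk$.
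\end{proof}

\begin{rmk}
The bound $p\leq2q$ cannot be removed, since the motivic cohomology $H^{p,q}$ of a smooth variety vanishes for $p>2q$ (see \cite{ADF}).
The bound $q<p$ excludes the top weight $2p$, which our method does not reach. We have no useful bound on the dimension of the models.
\end{rmk}

\section{Motivic lifts of attaching maps}\label{sec_lift}
Call an admissible complex \textit{even} if all its cells have types $(2j,j)$ with $j\geq2$. Such a complex is simply connected.
In this section we show that the problem of lifting a topological attaching map to an even complex is a rational problem.

Let $T\Xx=\Omega^\infty(\MGL\wedge\Xx)$ be the monad on pointed motivic spaces defined by algebraic cobordism,
and let $W_j=\Omega^\infty\Sigma^{2j,j}\MGL$. We rely on the following two results.
The first is the Wilson space hypothesis of Hill and Hopkins.

\begin{teo}\label{boxes}
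Over the field of complex numbers:
\begin{enumerate}[(1)]
\item {\normalfont(Bachmann--Hopkins, see \S1.4 of \cite{ABH})} For $j\geq2$, the motive of $W_j$ is a direct sum of motives $\ZZ(i)[2i]$.
\item {\normalfont(Bachmann--Engelmann--Mattis \cite{BEM})} The map $\Xx\to\Tot T^{\bullet+1}\Xx$ is an equivalence for every connected nilpotent
$2$-effective motivic space, and in particular for every even complex.
\end{enumerate}
\end{teo}

The next proposition follows the method outlined in Section 1 of \cite{ABH}, and we claim no originality for it.
We include the proof in order to have the precise range.

\begin{prop}\label{comparison}
Let $\Kk$ be an even complex, $q\geq3$ and $m\geq1$. Let $M$ be the cofibre of the map of degree $m$ on $S^{2q-2,q}$. The map
$\Map_*(M,\Kk)\to\Map_*(\Rea M,\Rea\Kk)$ has contractible fibre over the base point.
In particular it has trivial kernel on $\pi_0$ and is bijective on $\pi_1$.
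\end{prop}
\begin{proof}
The $j$-th slice of $\MGL$ is a finite sum of copies of $\Sigma^{2j,j}H\ZZ$. The $j$-th term of the slice tower is $j$-connective,
and so is its realization (see \cite{Ho}, \cite{Sp}). Call an $\MGL$-module \textit{free} if it is a sum of modules $\Sigma^{2j,j}\MGL$ with $j\geq2$.

Suppose that $\Xx$ is simply connected and that its reduced motive is a sum of motives $\ZZ(j)[2j]$. Then $\MGL\wedge\Xx$ is free.
Indeed, $j\geq2$ by connectivity, and the generators lift along the slice tower of $\MGL$ because $H^{2i+1,i}(\CC;\ZZ)=0$.
The resulting map of connective modules becomes an equivalence after base change to $H\ZZ$, so it is an equivalence.
This applies to $\Kk$, whose motive splits by the same vanishing. By Theorem \ref{boxes}(1) it also applies to $\Omega^\infty E$ for $E$ free,
since this is a weak product of spaces $W_j$. Hence each $T^k\Kk$ with $k\geq1$ is of the form $\Omega^\infty E$ with $E$ free.

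For $E$ free, the map $\Rea\Omega^\infty E\to\Omega^\infty\Rea E$ is an equivalence. This is known for $\Sigma^{2j,j}H\ZZ$ (see \cite{Vo}, \cite{Le}).
In a fibre sequence of infinite loop spaces of $1$-connective spectra, the base is the homotopy quotient of the total space by the fibre,
and $\Rea$ preserves such quotients. So the claim holds for each finite stage of the slice tower of $\Sigma^{2j,j}\MGL$.
It holds for this spectrum by connectivity, and for $E$ by taking finite products and filtered colimits.

Therefore $\Rea T^{\bullet+1}\Kk$ is the resolution of $\Rea\Kk$ defined by complex cobordism.
This resolution converges, since $\Rea\Kk$ is simply connected \cite{BCM}.
By Theorem \ref{boxes}(2), it suffices to prove the proposition with $\Kk$ replaced by $\Omega^\infty E$, for $E$ free.
We show that the fibre of the map between the mapping spectra $\mathrm{map}(M,E)$ and $\mathrm{map}(\Rea M,\Rea E)$ has no homotopy in degrees $\geq0$.
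By the slice tower and connectivity we may take $E=\Sigma^{2j,j}H\ZZ$. Then
$$\pi_k\,\mathrm{map}(M,E)=H^{2(j-q)+1-k,\,j-q}(\CC;\ZZ/m).$$
If $j\geq q$, this agrees with the topological group for all $k$ by Suslin's theorem \cite{Su}.
If $j<q$ it vanishes, and the topological group is concentrated in degree $2(j-q)+1<0$.
\end{proof}

We denote by $\Kk_\QQ$ the rationalization of a simply connected motivic space (see \cite{AFH}).
Its homotopy sheaves are those of $\Kk$ tensored with $\QQ$, and $\Rea\Kk\to\Rea\Kk_\QQ$ is a rational equivalence.

\begin{cor}\label{lifting}
Let $\Kk$ be an even complex, $K=\Rea\Kk$ and $S=S^{2q-1,q}$ with $q\geq3$. The map
$$\Map_*(S,\Kk)\lra\Map_*(S,\Kk_\QQ)\times_{\Map_*(S^{2q-1},K_\QQ)}\Map_*(S^{2q-1},K)$$
to the homotopy pullback is surjective on $\pi_0$.
\end{cor}
\begin{proof}
These are double loop spaces. The group $\pi_0$ of the target maps onto the fibre product of the groups $\pi_0$,
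and the kernel is a quotient of $\pi_{2q}(K)\otimes\QQ$.

Write an element of the fibre product as $(\beta/m,\alpha)$, with $\beta\in\pi_{2q-1,q}(\Kk)$ and $\Rea\beta=m\alpha$.
The composite of $\beta$ with the pinch map $M\to S$ has null realization, so it is null by Proposition \ref{comparison}.
Hence $\beta=m\beta'$ for some $\beta'$. The class $\alpha-\Rea\beta'$ is killed by $m$, so it extends to $\Sigma\Rea M$.
By Proposition \ref{comparison} the extension is the realization of a map $\Sigma M\to\Kk$.
Its restriction $\gamma$ to $S$ is torsion, so $\beta'+\gamma$ maps to $(\beta/m,\alpha)$.

Now let $\varepsilon\in\pi_{2q}(K)$ and $m\geq1$. Lift the composite $\Sigma\Rea M\to S^{2q}\stackrel{\varepsilon}{\to}K$ to a map $\Sigma M\to\Kk$,
and let $\gamma$ be its restriction to $S$. Then $\Rea\gamma$ comes with a null-homotopy.
So does the rationalization of $\gamma$, because $\Map_*(\Sigma M,\Kk_\QQ)$ is contractible.
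Together they define an element of $\pi_{2q}(K_\QQ)$, which extends $\varepsilon$ along the next map $S^{2q}\to S^{2q}$ of the Puppe sequence.
This map has degree $\pm m$. So $\gamma$ maps to the class of $\pm\varepsilon/m$, and the kernel is also in the image.
\end{proof}

\section{Realization of formal complexes}\label{sec_formal}
Let $K$ be a finite $3$-connected complex whose integer homology is torsion-free and concentrated in even degrees.
We may assume that $K$ has one vertex and that its other cells have even dimensions $\geq4$. Put $H_*=H_*(K;\QQ)$.

Let $\Dd$ be the $\Af^1$-localization of the derived category of Nisnevich sheaves of $\QQ$-vector spaces on smooth varieties.
The localization functor is symmetric monoidal. A pointed motivic space $\Xx$ has a coalgebra of chains $C(\Xx)$ in $\Dd$, with reduced part $\wt C(\Xx)$.
Its realization is the coalgebra of rational chains of $\Rea\Xx$. Put $C_j=\wt C(S^{2j,j})$. This complex is $j$-connective.

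\begin{lem}\label{rational}
If $K$ is rationally formal, there is a simply connected motivic space $\Yy$ with rational homotopy sheaves, together with equivalences
$$\wt C(\Yy)\simeq\bigoplus_{j\geq2}H_{2j}\otimes C_j\qquad\text{and}\qquad(\Rea\Yy)_\QQ\simeq K_\QQ,$$
which induce the same identification of the rational homology of $\Rea\Yy$ with $H_*$.
\end{lem}
\begin{proof}
Since $-1$ is a square in $\CC$, the transposition of $S^{2,1}\wedge S^{2,1}$ is homotopic to the identity.
So the symmetric powers of $C_1[-2]$ agree with its tensor powers. Hence there is a colimit-preserving symmetric monoidal functor $\Theta$,
from rational complexes with an extra grading by $q\geq0$ to $\Dd$, which sends $\QQ[p]$ in grading $q$ to $C_q[p-2q]$.
Its composite with realization forgets the extra grading.

Place $H_{2j}$ in grading $j$. Let $L$ be Quillen's dg Lie algebra of the coalgebra $H_*$ (see \cite{Q1}).
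It is freely generated by $\wt H_*[-1]$, it inherits the extra grading, and its Chevalley--Eilenberg coalgebra is equivalent to $H_*$.
A word of length $l$ and grading $q$ has degree $2q-l$, and $q\geq2l$. Its image under $\Theta$ is $(q-l)$-connective.
So $\Theta L$ is a Lie algebra in $\Af^1$-local complexes, with homology sheaves in degrees $\geq1$.

Apply Quillen's equivalence to the $1$-connective cover of its sections on each smooth variety, and sheafify.
We obtain a simply connected sheaf of spaces $\Yy$ with $\pi_{i+1}(\Yy)=H_i(\Theta L)$. It is $\Af^1$-local by \ref{morel}.
Its rational chains form the Chevalley--Eilenberg coalgebra of $\Theta L$ in complexes of sheaves.
This construction commutes with colimit-preserving symmetric monoidal functors, such as $\Af^1$-localization and $\Theta$.
So $C(\Yy)\simeq\Theta(H_*)$ as coalgebras. This gives the first equivalence.
It also shows that the simply connected space $\Rea\Yy$ is formal with homology coalgebra $H_*$, which gives the second.
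\end{proof}

\begin{teo}\label{formal}
Let $K$ be a finite $3$-connected complex whose integer homology is torsion-free and concentrated in even degrees. The following are equivalent:
\begin{enumerate}[(1)]
\item $K$ is rationally formal.
\item $K$ is homotopy equivalent to a smooth variety $X$ such that $H^n(X;\QQ)$ is pure of weight $n$ for all $n$.
\item $K$ is homotopy equivalent to a smooth, rational, algebraically elliptic affine variety $X$ for which the cycle map
$CH^*(X)\to H^{2*}(X;\ZZ)$ is an isomorphism.
\end{enumerate}
\end{teo}
\begin{proof}
Cycle classes are pure, so (3) implies (2). That (2) implies (1) is Theorem 2.6 of \cite{Du}.

Assume (1), and take $\Yy$ as in Lemma \ref{rational}. Let $K^{2n}$ be the $2n$-skeleton of $K$.
We construct by induction even complexes $\Kk_n$, equivalences $\Rea\Kk_n\simeq K^{2n}$ and maps $f_n:\Kk_n\to\Yy$ such that:
\begin{enumerate}[(a)]
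\item The composite $K^{2n}\simeq\Rea\Kk_n\to\Rea\Yy\to K_\QQ$ is homotopic to the canonical map.
\item The composite $\wt C(\Kk_n)\to\wt C(\Yy)\to\bigoplus_{j\leq n}H_{2j}\otimes C_j$ is an equivalence.
\end{enumerate}
We start with the point $\Kk_1$. Given $\Kk_n$, put $q=n+1$ and $S=S^{2q-1,q}$, and fix a homotopy in (a).

The map $f_n$ factors through $(\Kk_n)_\QQ$. Let $F$ be the fibre of $(\Kk_n)_\QQ\to\Yy$.
By (b), the cone of $C(f_n)$ is $C'=\bigoplus_{j\geq q}H_{2j}\otimes C_j$, which is $q$-connective.
By the relative Hurewicz theorem on stalks, the first non-zero sheaf $\pi_k(F)$ is the first non-zero homology sheaf of the cone
before $\Af^1$-localization, in degree $k+1$. This sheaf is strictly $\Af^1$-invariant, so localization does not change it.
Hence $F$ is $(q-1)$-connective and $\pi_{q-1}(F)=H_q(C')$. By \ref{morel},
$$\pi_{2q-1,q}(F)=\Hom_\Dd(C_q,C').$$

Each $2q$-cell $x$ of $K$ defines an element $x\otimes1$ of this group. We view it as a map of pairs $g_x$ from the cone on $S$ to
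$(\Yy,(\Kk_n)_\QQ)$. The realization of $g_x$ and the characteristic map of $x$ have the same class in
$\pi_{2q}(K_\QQ,K^{2n}_\QQ)=H_{2q}$. Choose a homotopy of pairs between them.
On the boundary, $g_x$, this homotopy and the attaching map of $x$ define a point of the homotopy pullback of Corollary \ref{lifting}.
Lift it to a map $\alpha_x:S\to\Kk_n$. If $q=2$ there is nothing to lift, since $\Kk_1$ is a point.

Let $\Kk_{n+1}$ be obtained by attaching cells along the maps $\alpha_x$.
The identification of $\Rea\alpha_x$ with the attaching map of $x$ gives an equivalence $\Rea\Kk_{n+1}\simeq K^{2n+2}$.
The identification of the rationalization of $\alpha_x$ with the boundary of $g_x$ extends $f_n$ to a map $f_{n+1}$.
Since we lifted a point of the homotopy pullback, the chosen homotopies of pairs are compatible with these identifications.
They extend the homotopy in (a) over the new cells. Property (b) holds because the cells $x$ form a basis of $H_{2q}$.

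For large $n$ we obtain an even complex $\Kk$ with $\Rea\Kk\simeq K$. Let $X$ be the variety given by Theorem \ref{main}.
Its motive is that of $\Kk$, which is a sum of motives $\ZZ(j)[2j]$. So its cycle map is an isomorphism.
\end{proof}

\begin{rmk}
For $X$ as in (3), every integer cohomology class extends to any smooth compactification.
So the weight filtration of \cite{CG} on $H^n(X;\ZZ)$ is also pure of weight $n$.
By Theorem \ref{formal}, this integral purity imposes nothing on the homotopy type of $K$ beyond rational formality.
The theorem also gives a partial answer to Problem 5.13 of \cite{GKW}.
\end{rmk}

\begin{example}
The following spaces are rationally formal, and hence homotopy equivalent to smooth affine varieties:
all closed $(2n-1)$-connected $4n$-manifolds with $n\geq2$, all simply connected finite complexes with the integer cohomology ring of a
quaternionic projective space, and the double suspension of any connected finite complex with cells only in even dimensions.
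\end{example}

\begin{rmk}
We do not know whether Theorem \ref{formal} holds for complexes with $2$-cells. Their motivic lifts are not simply connected,
and the arguments of Sections \ref{sec_lift} and \ref{sec_formal} do not apply.
Theorem \ref{main} has no such restriction, and realizes a complex as soon as its attaching maps lift.
For instance, by the theorem on polynomial maps of quadrics announced in \cite{ABH}, every $\alpha\in\pi_{2n-1}(S^m)$ lifts to a map
$S^{2n-1,n}\to S^{m,\lceil m/2\rceil}$. Granting this, $S^m\cup_\alpha e^{2n}$ is homotopy equivalent to a smooth affine variety for all $m\geq2$.
\end{rmk}

\end{document}
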